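\documentclass[10pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\def\A{{\mathbb A}}\def\C{{\mathbb C}}\def\K{{\mathbb K}}
\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}
\def\GL{{\rm GL}}\def\SL{{\rm SL}}\def\Sp{{\rm Sp}}\def\GSp{{\rm GSp}}
\def\As{{\rm As}}\def\Ad{{\rm Ad}}\def\Sym{{\rm Sym}}\def\Aut{{\rm Aut}}
\def\HH{\mathfrak H}\def\gs{\mathfrak g}\def\ff{{\bf f}}\def\hh{{\bf h}}
\def\ba{{\bf a}}\def\mm{{\bf m}}\def\ee{{\bf e}}
\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cM{\mathcal M}
\def\cP{\mathcal P}\def\cS{\mathcal S}\def\cV{\mathcal V}
\def\sg{{}^\sigma\!}\def\dbar{\overline\partial}
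\def\<{\langle}\def\>{\rangle}

\title[Four-dimensional Artin twists of elliptic curves]{Algebraicity of the central values of four-dimensional Artin twists of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Deligne's conjecture for an elliptic curve over $\Q$ twisted by an irreducible Artin representation into ${\rm GO}_4(\C)$ with even multiplier and with trace zero at complex conjugation. Neither solvability nor self-duality is assumed. It follows that the Birch--Swinnerton-Dyer quotient is rational over the compositum of any abelian field with a non-solvable quintic field having one real place. The proof uses Klingen Eisenstein classes in the second coherent cohomology of Siegel threefolds. It works in all weights, and also settles the remaining cases of Blasius' conjecture for products of three modular forms.
\end{abstract}

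\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over $\Q$, with real period $\Omega_+\in\R$ and imaginary period $\Omega_-\in\sqrt{-1}\,\R$. Let $\rho$ be an Artin representation of ${\rm Gal}(\overline\Q/\Q)$, and $d^\pm$ the dimensions of the eigenspaces of a complex conjugation $c$. Write $\gs(\chi)$ for the Gauss sum of a Dirichlet character $\chi$. Any formula of Birch--Swinnerton-Dyer type for $L(1,E,\rho)$ presupposes the following case of Deligne's conjecture \cite{Del79} (cf.\ \cite{DEW}).

\begin{conj}\label{C:Artin}
The function $L(s,E,\rho)$ is holomorphic at $s=1$, and for $\sigma\in\Aut(\C)$,
\[
\sigma\left(\frac{L(1,E,\rho)}{\gs(\det\rho)\,\Omega_+^{d^+}\Omega_-^{d^-}}\right)
=\frac{L(1,E,\sg\rho)}{\gs(\det\sg\rho)\,\Omega_+^{d^+}\Omega_-^{d^-}}.
\]
\end{conj}

For characters this comes from the theory of modular symbols. For odd two-dimensional $\rho$ it follows from work of Shimura \cite{Shi78} and Khare--Wintenberger \cite{KW09}. Bouganis and Dokchitser \cite{BD07} studied false Tate curve extensions. For four-dimensional orthogonal $\rho$ one can use the central value formulas for triple products, as in Harris--Kudla \cite{HK91} and Chen \cite[Theorem 1.4]{Che20}. These formulas require self-duality, so they do not survive a twist by a Dirichlet character of order greater than two. We remove this restriction.

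\begin{thm}\label{T:Artin}
Let $\rho:{\rm Gal}(\overline\Q/\Q)\to{\rm GO}_4(\C)$ be an irreducible Artin representation whose multiplier is even and such that ${\rm tr}\,\rho(c)=0$. Then Conjecture \ref{C:Artin} holds for $\rho$ and every $E$.
\end{thm}

This class of representations is stable under all Dirichlet twists. For general $\rho$ the conjecture remains open.

\begin{corollary}\label{C:BSD}
Let $F$ be a quintic field with exactly one real place and with non-solvable Galois closure. Let $L$ be the compositum of $F$ with a finite abelian extension of $\Q$, with signature $(r_1,r_2)$ and discriminant $D_L$. Then for every $E/\Q$,
\[
\frac{|D_L|^{1/2}\,L(1,E/L)}{\Omega_+^{r_1+r_2}\,|\Omega_-|^{r_2}}\in\Q.
\]
\end{corollary}

\subsection{Main results}

Let $\K$ be a real quadratic field of discriminant $\Delta$, or $\K=\Q\times\Q$ and $\Delta=1$. Let $\Pi$ be the unitary cuspidal representation of $\GL_2(\A_\K)$ attached to a holomorphic newform of weight $(l,m)\in\Z_{\ge1}^2$, with central character $\omega_\Pi$ of finite order. If $\K$ is a field, we assume $l\equiv m\pmod 2$. If $\K$ is split, then $\Pi$ is just a pair of elliptic newforms of weights $l$ and $m$. For $\sigma\in\Aut(\C)$, let $\sg\Pi$ be the representation attached to the conjugate newform \cite{Shi78}. Its weight is $(l,m)$ or $(m,l)$ according as $\sigma$ fixes $\Delta^{1/2}$ or not.

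Let $f$ be a normalized newform of weight $k\ge l+m$, level $N$ and nebentypus $\omega_f$, with unitary representation $\pi(f)$. Put
\[
\chi=\omega_f\cdot\omega_\Pi|_{\A^\times},\qquad
\<f,f\>=\int_{\Gamma_0(N)\backslash\HH}|f(\tau)|^2y^{k-2}\,dx\,dy.
\]
Let $\As(\Pi)$ be the Asai transfer of $\Pi$ to $\GL_4(\A)$, which is the tensor product when $\K$ is split \cite{Ram00,Ram02,Kri03}. We consider the Euler product over the finite places
\[
L(s,f\times\Pi)=L^{(\infty)}\bigl(s-\tfrac{k+l+m-3}{2},\,\pi(f)\times\As(\Pi)\bigr).
\]
It is entire, since the archimedean parameters show that no twist of $\pi(f)^\vee$ occurs in $\As(\Pi)$. Its critical points are the integers $n$ with $l+m-1\le n\le k-1$.

\begin{thm}\label{T:main}
For every critical point $n$ and every $\sigma\in\Aut(\C)$,
\[
\sigma\left(\frac{L(n,f\times\Pi)}{\pi^{4n+4-2l-2m}\,\Delta^{1/2}\,\gs(\chi)^2\,\<f,f\>^2}\right)
=\frac{L(n,\sg f\times\sg\Pi)}{\pi^{4n+4-2l-2m}\,\Delta^{1/2}\,\gs(\sg\chi)^2\,\<\sg f,\sg f\>^2}.
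\]
\end{thm}

Theorem \ref{T:Artin} will be deduced from the case $(k,l,m)=(2,1,1)$.

\begin{rmk}
When $\chi=1$ and $n$ is the centre, Theorem \ref{T:main} is contained in \cite{HK91} and \cite{Che20}, and we quote that case. Furusawa and Morimoto \cite{FM} obtained further cases from their work on ${\rm SO}(V)\times\GL_2$ for definite $V$, which requires $l,m\ge2$. Chen \cite{Che22} treats all critical points under regularity conditions. For split $\K$, these force all three weights to be at least $4$ and to differ pairwise by at least $3$. Theorem \ref{T:main} has no regularity, ramification or non-vanishing hypothesis.
\end{rmk}

\begin{rmk}
Triple products of balanced weights were treated by Garrett--Harris \cite{GH93} and Chen \cite{Che21}. Together with their results, Theorem \ref{T:main} proves the conjecture of Blasius \cite{Bla87} for every triple of elliptic newforms.
\end{rmk}

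\begin{rmk}
The proof of Theorem \ref{T:Artin} applies to $\rho_1\otimes\rho_2$ for any odd irreducible two-dimensional $\rho_1,\rho_2$, even if the product is reducible. Hence Conjecture \ref{C:Artin} also holds for ${\rm Ad}^0\rho_1\otimes\psi$, for every Dirichlet character $\psi$ with $L(1,E,\psi)\ne0$.
\end{rmk}

\subsection{An outline of the proof}

Restrict a Klingen Eisenstein series on $\GSp_4$, induced from $f$, to a Hilbert modular surface, and integrate it against a form in $\Pi$. This is the similitude version of the ${\rm SO}_4\times\GL_2$ integral of \cite{GPS87,GPSR97}. It represents $L(s,f\times\Pi)$ divided by a twisted adjoint $L$-function of $f$.

We choose the archimedean section so that the Eisenstein series is a $\dbar$-closed $(0,2)$-form. Then $\Pi$ enters only through a holomorphic form, and so weight one is allowed. The Eisenstein class becomes rational after division by $\<f,f\>$. The adjoint $L$-value supplies the second factor $\<f,f\>$.

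The interpretation of period integrals by coherent cohomology and rational differential operators is due to Harris; see \cite{Har86,HK91} and \cite[\S\,3]{Che20}. Cuspidal classes in $H^2$ of Siegel threefolds were restricted to products of modular curves in \cite{Har04,LPSZ}. Boundary coherent cohomology was studied in general by Harris and Zucker \cite{HZ94}. Our rationality argument is a form of the Manin--Drinfeld principle, as in \cite{Har84}. We have to carry it out beyond the range of convergence: for elliptic curves, the relevant point lies on the unitary axis.

The Eisenstein classes are constructed in \S\,\ref{S:2} and the differential operator in \S\,\ref{S:3}. The period is computed in \S\,\ref{S:4}, and the theorems are proved in \S\,\ref{S:5}.

\subsection{Notation}

Let $\A$ be the adeles of $\Q$, and $|\cdot|$ the absolute value on the finite ideles $\A_f^\times$. Dirichlet characters are regarded as Hecke characters, with value $\chi(p)$ on a uniformizer at an unramified prime $p$. Put $\ee(x)=\exp(2\pi\sqrt{-1}\,x)$ and $(x)_j=x(x+1)\cdots(x+j-1)$. For $\sigma\in\Aut(\C)$, let $u_\sigma\in\widehat\Z^\times$ be its cyclotomic character. Write $\bar f$ for the newform with complex conjugate coefficients. A number depending on $f$, $\Pi$, etc.\ is called \emph{equivariant} if applying $\sigma$ to it has the same effect as applying $\sigma$ to the data. Haar measures on totally disconnected groups give rational volume to open compact subgroups.

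In \S\S\,\ref{S:2}--\ref{S:4} we fix a critical point $n$ with $2n\ge k+l+m-2$, and put
\[
r=2n+2-k-l-m,\qquad e=k-1-n,\qquad d=k+r-2.
\]
Thus $0\le r\le k-2$, $e\ge0$, $k=l+m+r+2e$ and $\chi(-1)=(-1)^r$. In those sections we assume
\begin{equation}\label{E:notselfdual}
(r,\chi)\ne(0,1).
\end{equation}
We speak of the \emph{exceptional case} when $r=1$ and $\pi(f)\simeq\pi(f)\otimes\chi$. It does not occur for $k=2$.

\section{Eisenstein classes in coherent cohomology}\label{S:2}

\subsection{Groups and coordinates}

Let $G$ be the similitude group of the symplectic form ${\rm tr}_{\K/\Q}\circ\det$ on $\K^2$, with multiplier $\nu$. It contains
\[
H=\{h\in\GL_2(\K)\mid\det h\in\Q^\times\},
\]
viewed as an algebraic group over $\Q$. A superscript $+$ means $\nu>0$. Let $\varepsilon_1,\varepsilon_2$ be the idempotents of $\K\otimes\C$. Then $v_1=\varepsilon_1+\varepsilon_2$ and $v_2=\Delta^{1/2}(\varepsilon_1-\varepsilon_2)$ form a $\Q$-basis of $\K$. We identify $G$ with $\GSp_4$ by using this basis on the second copy of $\K$ and the dual basis on the first.

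A point $Z$ of the Siegel half-space $\HH_2$ is a symmetric bilinear form on $\K\otimes\C$. The usual factor of automorphy $J=J(\gamma,Z)$ lies in $\GL(\K\otimes\C)$. We write the matrices of $Z$ in the bases $(v_i)$ and $(\varepsilon_i)$ as
\[
\begin{pmatrix}\tau&\zeta\\ \zeta&\tau'\end{pmatrix}
\quad\text{and}\quad
\begin{pmatrix}\tau_1&z\\ z&\tau_2\end{pmatrix},
\qquad\text{so that}\quad \tau=\tau_1+2z+\tau_2,\quad \zeta=\Delta^{1/2}(\tau_1-\tau_2).
\]
The symmetric space of $H$ is $\HH^2=\{z=0\}$. Put $Y={\rm Im}\,Z$.

Let $P$ be the Klingen parabolic subgroup, consisting of the $q\in G$ with last row $(0,0,0,\lambda(q))$, and $N_P$ its unipotent radical. Rows and columns $1,3$ give a homomorphism $P\to\GL_2$, $q\mapsto\bar q$, through which $P(\R)^+$ acts on $\tau$. Let $\mm(g_1,\lambda)$ be the element of the standard Levi subgroup with invariants $\bar q=g_1$ and $\lambda(q)=\lambda$. Put $\ba(y)={\rm diag}(y,1)$, viewed in $\GL_2$ or in $H$. Its image in $G$ is ${\rm diag}(y,y,1,1)=\mm(\ba(y),1)$. The height function
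\[
\hh(Z,g)=t(Z)\,|\nu(q)\lambda(q)^{-2}|\quad(g\in qG(\widehat\Z),\ q\in P(\A_f)),\qquad
t(Z)={\rm Im}\,\tau'-\frac{({\rm Im}\,\zeta)^2}{{\rm Im}\,\tau},
\]
is invariant under $P(\Q)^+$.

\subsection{Coherent cohomology}\label{SS:coh}

Let $V'=\Sym^d(\K\otimes\C)$. Its dual $V$ is the space of homogeneous polynomials of degree $d$ in $\xi\in\K\otimes\C$. For functions $F$ and $\Psi$ on $\HH_2$ with values in $V'$ and $V$, put
\[
(F|\gamma)(Z)=(\det J)^{r-2}\,\Sym^d(J)^{-1}F(\gamma Z),\qquad
(\Psi|\gamma)(Z)(\xi)=\nu(\gamma)^3(\det J)^{-r-1}\,\Psi(\gamma Z)(J\xi).
\]
Then $\<F,\Psi\>\,d\tau\wedge d\zeta\wedge d\tau'$ transforms as a differential form. We use the same notation for vector-valued forms on $\HH_2\times G(\A_f)$, with $\gamma\in G(\Q)^+$ acting on both variables. This defines automorphic vector bundles $\cV'$ and $\cV$ on the Siegel threefolds, of classical weights $(k,2-r)$ and $(1+r,3-k)$.

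At neat level, take a smooth projective toroidal compactification whose reduced boundary $\partial$ has simple normal crossings. Let $\cV^{\rm can}$ be the canonical extension and $\cV^{\rm sub}=\cV^{\rm can}(-\partial)$, and likewise for $\cV'$. Cohomology groups are direct limits over the level. We use the following results of Harris \cite{Har86,Har90}; see also \cite{FC90,HZ94,Su}.

\begin{itemize}
\item[(H1)] The cohomology of the canonical (resp.\ subcanonical) extension is computed by the Dolbeault complex of forms which, with all their invariant derivatives, are slowly increasing (resp.\ rapidly decreasing). These complexes are the global sections of fine resolutions.
\item[(H2)] The canonical models give a semilinear action of $\Aut(\C)$ commuting with $G(\A_f)$. We normalize the rational structures by the Mumford charts at the cusps. Thus $\sigma$ sends an expansion $\sum_Tc(T,g)\ee({\rm tr}\,TZ)$ to the one with coefficients $\sigma(c(T,\ba(u_\sigma^{-1})g))$.
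\item[(H3)] Serre duality $H^1(\cV'^{\rm sub})\times H^2(\cV^{\rm can})\to\C$ is given by
\[
[\beta,\alpha]=\int_{G(\Q)^+\backslash\HH_2\times G(\A_f)}\<\beta\wedge\alpha\>\wedge d\tau\wedge d\zeta\wedge d\tau'\,dg,
\]
and it is equivariant. The factor $(2\pi\sqrt{-1})^{-3}$ of the trace map cancels against the factor $(2\pi\sqrt{-1})^3$ in a rational logarithmic $3$-form.
\item[(H4)] Every class in $H^2_!(\cV)={\rm im}(H^2(\cV^{\rm sub})\to H^2(\cV^{\rm can}))$ is represented by a harmonic automorphic form that is square-integrable modulo the centre.
\end{itemize}
The analogues of (H1)--(H3) hold for $H$.

\subsection{Sections on the boundary}

For $\kappa\in\Z$, let $\cM_\kappa$ be the space of functions $\ff$ on $\HH\times G(\A_f)$ that are right invariant under an open subgroup, holomorphic in $\tau$ and at the cusps, and satisfy
\[
\ff(\bar\gamma\tau,\gamma g)=j(\bar\gamma,\tau)^k\lambda(\gamma)^\kappa\,\ff(\tau,g)\qquad(\gamma\in P(\Q)^+).
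\]
Each $\ff_g(\tau,g_1)=\ff(\tau,\mm(g_1,1)g)$ is an adelic elliptic modular form of weight $k$. Accordingly $\cM_\kappa$ is the direct sum of a cuspidal part $\cS_\kappa$ and an Eisenstein part.

Let $\cS_\kappa(f,\chi)$ consist of those $\ff$ for which every $\ff_g$ lies in the $\GL_2(\A_f)$-module generated by $f$, and
\[
\ff(\tau,\mm(1,\lambda)g)=\chi(\lambda)^{-1}|\lambda|^{-\kappa}\,\ff(\tau,g).
\]
This representation is induced from $P(\A_f)$, and $\cS_\kappa$ is the direct sum of such spaces. A cuspidal $\ff$ has an expansion $\sum_{y\in\Q_{>0}}W_\ff(\ba(y)g)\ee(y\tau)$. We let $\Aut(\C)$ act as in (H2), so that
\begin{equation}\label{E:sigmaW}
W_{\sigma\ff}(g)=\sigma\bigl(W_\ff(\ba(u_\sigma^{-1})g)\bigr),\qquad(\sigma\ff)_g=\sigma(\ff_g).
\end{equation}
For $\ff'\in\cM_{2-r}$, the $V'$-valued function $F_{\ff'}(Z,g)=\ff'(\tau,g)v_1^d$ is invariant under $P(\Q)^+$. Let
\[
\delta:H^0(\partial,\cV'^{\rm can})\longrightarrow H^1(\cV'^{\rm sub})
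\]
be the connecting homomorphism. It commutes with $G(\A_f)$ and $\Aut(\C)$.

\begin{lemma}\label{L:boundary}
\begin{itemize}
\item[(1)] There are inclusions $\cS_{2-r}\subset H^0(\partial,\cV'^{\rm can})\subset\cM_{2-r}$, compatible with $G(\A_f)$ and $\Aut(\C)$.
\item[(2)] Let $\varrho$ be a smooth function on $\R_{>0}$ that vanishes on $(0,C]$, with $C$ large, and equals $1$ near $\infty$. For $\ff'\in\cS_{2-r}$, the class $\delta\ff'$ is represented, up to a universal sign, by $\dbar\Theta$, where
\[
\Theta=\sum_{\gamma\in P(\Q)^+\backslash G(\Q)^+}(\varrho(\hh)F_{\ff'})|\gamma.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Over a one-dimensional cusp, a section is a holomorphic $V'$-valued function of $(\tau,\zeta)$. For some integer $M>0$, it is invariant under $\zeta\mapsto\zeta+M$, while $\zeta\mapsto\zeta+M\tau$ acts on it by $\Sym^d$ of a non-trivial unipotent element fixing $v_1$. Expand it in a Fourier series in $\zeta$. A unipotent operator has no eigenvalue other than $1$, so only the constant term survives, and this term lies in $\C v_1^d$. We thus obtain an element of $\cM_{2-r}$.

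The fibre over a zero-dimensional cusp is a connected union of complete toric varieties on which the bundle is trivial. It meets the closures of the components just considered. Hence the section is determined by its image in $\cM_{2-r}$.

Conversely, let $\ff'$ be cuspidal and put $F=F_{\ff'}$. Let $\widetilde F=\sum F|\gamma$, summed over the cosets represented in the Siegel parabolic subgroup. This is a convergent Fourier series supported on semi-positive $T$ of rank one. The functions $F$ and $\widetilde F$ are holomorphic local sections of $\cV'^{\rm can}$ over the standard one-dimensional and zero-dimensional cusps respectively. Their restrictions to $\partial$ give $\ff'$, extended by zero. Together with (H2), this proves (1).

For (2), we may take $g\in G(\widehat\Z)$ and $Z$ in a Siegel set, where $1\ll{\rm Im}\,\tau\ll{\rm Im}\,\tau'\asymp t(Z)$. If $\gamma\in\Sp_4(\Z)$ has last row $(x,x')\in\Z^2\times\Z^2$, then $t(\gamma Z)^{-1}\ge Y(x,x)$. So the terms of $\Theta$ with $x\ne0$ vanish when $C$ is large.

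The remaining terms are those of $\widetilde F$, multiplied by cut-off functions. They are indexed by primitive vectors $\pm\ell$, $\ell=\ell_1v_1+\ell_2v_2$, and have the shape $f_\ell(Z(\ell,\ell))\ell^d$, with $f_\ell$ in a finite set of cusp forms. Since $Y(\ell,\ell)\gg\ell_1^2\,{\rm Im}\,\tau+\ell_2^2\,{\rm Im}\,\tau'$, the sum of those with $\ell_2\neq0$ decays exponentially in ${\rm Im}\,\tau'$, with all its derivatives. Therefore $\Theta$ differs from each of the above local holomorphic lifts by a rapidly decreasing section. By (H1), this proves (2).
\end{proof}

\subsection{Eisenstein classes}

Define a holomorphic $V$-valued function by
\[
\Psi_0(Z)(\xi)=Z(\xi,v_1)^d\,Z(v_1,v_1)^{-r-1}.
\]
For $\ff\in\cS_{2+r}(f,\chi)$, put
\begin{equation}\label{E:omega}
\omega_\ff(Z,g)=|\nu(g)|^{k+2}\,\ff(-\bar\tau,\ba(-1)g)\,\Psi_0(Y)\,d\bar\tau\wedge d\bar\zeta .
\end{equation}
This form is independent of $\tau'$, hence $\dbar$-closed.

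It is also invariant under $P(\Q)^+$. Indeed, let $\gamma\in P(\Q)^+$ and $j=j(\bar\gamma,\tau)$. Then $Jv_1=jv_1$, $\det J=j\lambda$, ${\rm Im}(\gamma Z)=\nu\,{}^t\!J^{-1}Y\bar J^{-1}$ and $\gamma^*(d\tau\wedge d\zeta)=\nu^2\lambda^{-1}j^{-3}\,d\tau\wedge d\zeta$. So $|\gamma$ multiplies $\Psi_0(Y)\,d\bar\tau\wedge d\bar\zeta$ by $\nu^{k+2}\lambda^{-r-2}\bar j^{-k}$, and it multiplies the rest of (\ref{E:omega}) by the inverse factor.

We may therefore form
\[
\cE(\ff,s)=\sum_{\gamma\in P(\Q)^+\backslash G(\Q)^+}(\hh^s\omega_\ff)|\gamma .
\]
Lifted to $G(\A)$, this is a vector of Eisenstein series attached to flat sections that are finite under a maximal compact subgroup. On $\Sp_4$, the normalized inducing datum is $\chi|\cdot|_\A^{r+2s}\otimes\pi(f)$. We refer to \cite{MW95} for the general theory.

Let $I_p$ be the component of $\cS_{2+r}(f,\chi)$ at $p$. For $r>0$ it is a standard module, since $\pi(f)$ is tempered. The kernel $I_p^0$ of the intertwining operator is then its unique maximal submodule. In the exceptional case, call $\ff$ \emph{admissible} if it is a pure tensor whose component at some prime $p$ lies in $I_p^0$. In all other cases every $\ff$ is admissible. This notion is preserved by $\Aut(\C)$.

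\begin{lemma}\label{L:closed}
If $\ff$ is admissible, then $\cE(\ff,s)$ is holomorphic at $s=0$. Its value $\cE(\ff)$ is $\dbar$-closed, and so defines a class in $H^2(\cV^{\rm can})$.
\end{lemma}

\begin{proof}
For $r=0$, the point $s=0$ lies on the unitary axis, where Eisenstein series are holomorphic. For $r>0$, the poles are those of the global intertwining operator. This is a product of finitely many local operators, all holomorphic at $s=0$, and of
\[
L^S(r+2s,\Ad f\otimes\chi)\,/\,L^S(r+1+2s,\Ad f\otimes\chi).
\]
The quotient has a pole at $s=0$ only in the exceptional case. That pole is simple, and it is cancelled by admissibility.

The argument applies to any archimedean vector. So it applies also to the Eisenstein series attached to $\dbar\log t\wedge\omega_\ff$. As $\dbar\cE(\ff,s)$ is $s$ times that series, it vanishes at $s=0$.
\end{proof}

\begin{lemma}\label{L:pairing}
For admissible $\ff\in\cS_{2+r}(f,\chi)$ and $\ff'\in\cS_{2-r}(\bar f,\chi^{-1})$, the number $[\delta\ff',\cE(\ff)]/\<f,f\>$ is equivariant.
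\end{lemma}

\begin{proof}
Unfolding $\dbar\Theta$ gives the integral of
\[
\dbar\varrho(\hh)\wedge\<F_{\ff'},\,\omega_\ff+M\omega_\ff\>\wedge d\tau\wedge d\zeta\wedge d\tau'
\]
over $P(\Q)^+\backslash\HH_2\times G(\A_f)$. Here $\omega_\ff+M\omega_\ff$ is the constant term of $\cE(\ff)$ along $P$, and $M$ is the intertwining operator.

The term $M\omega_\ff$ contributes nothing. For $r>0$, the two terms contribute constant multiples of $\int\varrho'(t)\,dt=1$ and $\int\varrho'(t)t^{-r}dt$. Their sum is independent of $\varrho$, so the second constant is zero. For $r=0$, the term $M\omega_\ff$ belongs to the Weyl conjugate of the inducing datum. This conjugate is a different representation of the Levi subgroup: equality would force $\pi(f)\simeq\pi(f)\otimes\chi$, which is impossible for $\chi$ even and non-trivial and $k\ge2$. So its contribution vanishes by orthogonality.

In the term with $\omega_\ff$, only the $d\bar\tau'$-component of $\dbar\varrho(\hh)$ matters. The integral over $\tau'$ gives a rational number. The integral over $\zeta$ gives a rational multiple of $\sqrt{-1}\,y$, where $\tau=x+\sqrt{-1}\,y$. Since $\<v_1^d,\Psi_0(Y)\>=y^{k-3}$, the Iwasawa decomposition yields
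\[
[\delta\ff',\cE(\ff)]=c\int_{G(\widehat\Z)}(\ff'_g,\ff_g)\,dg .
\]
Here $c\in\Q^\times$ depends only on the measures, and
\[
(\ff_1,\ff_2)=\int_{\GL_2(\Q)^+\backslash\HH\times\GL_2(\A_f)}
\ff_1(\tau,g_1)\,\ff_2(-\bar\tau,\ba(-1)g_1)\,|\det g_1|^k\,y^{k-2}\,dx\,dy\,dg_1 .
\]
This is an invariant pairing, up to the twist by $|\det|^k$, between the irreducible modules generated by $\bar f$ and $f$. Such a pairing is unique up to scalars. Its value on the two newforms is $\<f,f\>$ times a non-zero rational number depending only on $N$. Hence $(\ff_1,\ff_2)/\<f,f\>$ is equivariant. The integral over $G(\widehat\Z)$ is a finite sum, so the lemma follows from (\ref{E:sigmaW}).
\end{proof}

\subsection{Rationality}

We need two facts on Hecke eigenvalues.

\begin{itemize}
\item[(A)] Suppose that a representation induced from a cuspidal datum on a proper Levi subgroup of $G$ has, at almost all primes, the Satake parameters of a representation induced from a cuspidal datum on the Levi subgroup of $P$. Then the two data are Weyl conjugate.
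\item[(B)] (Kudla--Rallis \cite{KR90}, \cite[\S\,7.2]{KR94}.) Let $\Sigma$ be a cuspidal representation of $\Sp_4(\A)$ and $\eta$ a Dirichlet character. The poles of the twisted standard $L$-function $L^S(s,\Sigma\otimes\eta)$ in ${\rm Re}\,s\ge1$ are simple, lie in $\{1,2\}$, and occur only if $\eta^2=1$. If $s=2$ is a pole, then $\Sigma$ has a non-zero theta lift to the orthogonal group of a binary quadratic space with character $\eta$.
\end{itemize}

Fact (A) follows from the classification theorem of Jacquet--Shalika \cite{JS81}. Indeed, the spin parameter of a Klingen datum is an isobaric sum of two cuspidal representations of $\GL_2$, whereas those of the other data contain characters. Moreover, one summand and the central character determine the Klingen datum.

\begin{lemma}\label{L:interior}
No non-zero class in $H^2_!(\cV)$ is a Hecke eigenvector, at almost all primes, with the eigenvalues of $\cS_{2+r}(f,\chi)\otimes|\nu|^{k+2}$.
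\end{lemma}

\begin{proof}
By (H4), such a class gives a representation $\Sigma$ in the discrete spectrum with these eigenvalues, whose archimedean component has $\dbar$-cohomology in degree $2$ with coefficients in $V$. Hence $\Sigma_\infty|_{\Sp_4(\R)}$ has infinitesimal character $(k-1,r)$. It also contains a vector on which the centre of ${\rm U}(2)$ acts with weight
\begin{equation}\label{E:weight}
(1+r)+(3-k)-4=r-k.
\end{equation}

Suppose that $\Sigma$ is cuspidal. A constituent of its restriction to $\Sp_4(\A)$ has twisted standard $L$-function
\[
L^S(s,\Sigma\otimes\chi)=L^S(s,\Ad f\otimes\chi)\,L^S(s+r,\chi^2)\,\zeta^S(s-r).
\]
The first two factors do not vanish on ${\rm Re}\,s\ge1$, so there is a pole at $s=r+1$. By (B), $\chi^2=1$ and $r\le1$. For $r=0$ the pole would be at least double, so $r=1$.

Then $\chi$ is odd, and the binary space in (B) is definite. Thus $\Sigma_\infty|_{\Sp_4(\R)}$ consists of lowest and highest weight modules, with extreme types of classical weight $\pm(k_1,k_2)$, $k_1\ge k_2\ge1$. Their infinitesimal character is $(k_1-1,k_2-2)$. Since $k\ge3$, this forces $k_1=k$. All central weights therefore have absolute value at least $k+1$, contradicting (\ref{E:weight}).

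Suppose that $\Sigma$ is residual. By (A), it is generated by residues at $s=0$ of Eisenstein series with our inducing datum. By the proof of Lemma \ref{L:closed}, we are in the exceptional case, and $\Sigma_\infty$ is the Langlands quotient. This is the unique irreducible submodule of the induced representation with the opposite exponent. That representation contains a holomorphic vector of weight $(k,1)$, namely the archimedean component of the functions $F_{\ff'}$. So $\Sigma_\infty$ lies in the submodule generated by this vector. Again all central weights have absolute value at least $k+1$, a contradiction.
\end{proof}

\begin{prop}\label{P:rational}
For admissible $\ff\in\cS_{2+r}(f,\chi)$ and $\sigma\in\Aut(\C)$, we have
\[
\sigma\left(\frac{\cE(\ff)}{\<f,f\>}\right)=\frac{\cE(\sigma\ff)}{\<\sg f,\sg f\>}\qquad\text{in }H^2(\cV^{\rm can}).
\]
\end{prop}

\begin{proof}
Let $\alpha$ be the difference of the two sides. At almost all primes it is an eigenvector with the eigenvalues of $\cS_{2+r}(\sg f,\sg\chi)\otimes|\nu|^{k+2}$. By Lemma \ref{L:interior}, it suffices to prove that $\alpha\in H^2_!(\cV)$. By Serre duality, $H^2_!(\cV)$ is the annihilator of the kernel of $H^1(\cV'^{\rm sub})\to H^1(\cV'^{\rm can})$. This kernel is the image of $\delta$. So we must show that $[\delta\ff',\alpha]=0$ for every boundary section $\ff'$.

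Lemma \ref{L:pairing} and (H3) give this on $\cS'=\cS_{2-r}(\sg\bar f,\sg\chi^{-1})$. The functional $[\delta(\cdot),\alpha]$ also kills every generalized Hecke eigenspace whose eigenvalues differ from those of $\cS'$. By Lemma \ref{L:boundary}(1) and (A), there remains only a summand $\cS''$ of $\cS_{2-r}$ whose datum is Weyl conjugate to that of $\cS'$. Weyl conjugation changes the sign of the exponent, so such a summand occurs only for $r=0$.

Let $r=0$ and $\ff''\in\cS''$. The Eisenstein series $\sum_\gamma(\hh^sF_{\ff''})|\gamma$ is regular at $s=0$, which lies on the unitary axis. As in Lemma \ref{L:closed}, its value there is killed by $\dbar$, so it is a global section of $\cV'^{\rm can}$. Its restriction to $\partial$ is its constant term $\ff''+M\ff''$, with $M\ff''\in\cS'$. Hence $\delta\ff''=-\delta M\ff''$ lies in $\delta(\cS')$, and it is orthogonal to $\alpha$.
\end{proof}

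\section{A differential operator}\label{S:3}

\subsection{Construction}

Put $a=l+r+e-1$ and $b=m+r+e-1$, so that $a+b=d$ and $a,b\ge e$. For a $V$-valued function $\Psi$, write $\Psi[j]=\<\varepsilon_1^j\varepsilon_2^{d-j},\Psi\>$. For $i,j\ge0$ with $i+j\le e$, define the positive rational numbers
\[
c_{ij}=\frac1{(l)_i(m)_j}\sum_{\mu=0}^{\min(i,j)}\frac{(n)_\mu}{\mu!}\binom b{i-\mu}\binom a{j-\mu}.
\]
Our operator is
\begin{equation}\label{E:D}
\cD\Psi=\sum_{i+j+w=e}\frac{(-1)^{i+j}c_{ij}}{w!}\,
\partial_{\tau_1}^i\partial_{\tau_2}^j\partial_z^w\,\Psi[a+i-j]\,\Big|_{z=0}.
\end{equation}
We write $|_{l,m}$ for the usual action of $\SL_2(\R)^2$ of weight $(l,m)$.

\begin{lemma}\label{L:equivariance}
For $h\in\SL_2(\R)^2$, we have $\cD(\Psi|h)=(\cD\Psi)|_{2-l,2-m}h$.
\end{lemma}

\begin{proof}
To a holomorphic function $\varphi$ on $\HH^2$, attach the polar part along $z=0$
\[
\Phi(\varphi)=\sum_{i+j\le e}c_{ij}\,(\partial_{\tau_1}^i\partial_{\tau_2}^j\varphi)\,
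z^{i+j-e-1}\,\varepsilon_1^{a+i-j}\varepsilon_2^{b-i+j}.
\]
We regard it as a $V'$-valued meromorphic germ modulo holomorphic germs. We claim that
\begin{equation}\label{E:Phi}
\Phi(\varphi|_{l,m}h)=\Phi(\varphi)|h.
\end{equation}

First take $\varphi=1$, so that $\Phi(1)=z^{-e-1}\varepsilon_1^a\varepsilon_2^b$. The claim is immediate for upper triangular $h$. For the inversion $w_0:Z\mapsto-Z^{-1}$ we find
\[
\Phi(1)|w_0=\tau_1^{-l}\tau_2^{-m}z^{-e-1}
\Bigl(1-\frac{z^2}{\tau_1\tau_2}\Bigr)^{-n}
\Bigl(\varepsilon_1-\frac z{\tau_2}\varepsilon_2\Bigr)^a
\Bigl(\varepsilon_2-\frac z{\tau_1}\varepsilon_1\Bigr)^b .
\]
By the binomial theorem, its polar part is $\Phi(\tau_1^{-l}\tau_2^{-m})$. Since $\Phi$ commutes with translations, the claim holds for $\varphi=1$ on the big cell, and hence for all $h$ by continuity.

It follows that (\ref{E:Phi}) holds for all translates $\varphi=(\tau_1-x_1)^{-l}(\tau_2-x_2)^{-m}$ of $1$. As $l,m\ge1$, these span the jets of every order at every point. Both sides of (\ref{E:Phi}) are differential operators in $\varphi$, so the claim holds in general.

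Consequently $(\varphi,\Psi)\mapsto{\rm Res}_{z=0}\<\Phi(\varphi),\Psi\>\,dz\wedge d\tau_1\wedge d\tau_2$ is an equivariant bidifferential operator with values in $2$-forms. Integration by parts replaces it canonically by one of order zero in $\varphi$. That operator is $\varphi\cdot\cD\Psi\,d\tau_1\wedge d\tau_2$, which is therefore equivariant as well.
\end{proof}

\begin{lemma}\label{L:value}
There is a constant $C\in\Q^\times$, symmetric in $l$ and $m$, such that
\[
\cD\Psi_0=C\,\tau_1^a\tau_2^b(\tau_1+\tau_2)^{-r-1-e}.
\]
\end{lemma}

\begin{proof}
Let $\Psi_1$ be the function whose components $\Psi_1[j]$ are all equal to $(\tau_1-2z+\tau_2)^{-r-1}$. Direct substitution gives $\Psi_1|w_0=(-1)^{r+1}\Psi_0$. By (\ref{E:D}),
\[
\cD\Psi_1=C_1(\tau_1+\tau_2)^{-r-1-e},\qquad
C_1=(r+1)_e\sum_{i+j+w=e}\frac{2^wc_{ij}}{w!}>0.
\]
Lemma \ref{L:equivariance} for $h=w_0$ gives the formula, with $C=(-1)^eC_1$.
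\end{proof}

\subsection{The cohomological period}

Let $\phi\in\Pi$ be a holomorphic vector of weight $(l,m)$. Writing $\tau_i=x_i+\sqrt{-1}\,y_i$, define a function on $\HH^2\times H(\A_f)$ by
\[
\varphi(\tau_1,\tau_2,h)=y_1^{-l/2}y_2^{-m/2}\,|\nu(h)|^{-(l+m)/2}\,
\phi\left(\begin{pmatrix}y_i&x_i\\0&1\end{pmatrix}_{i=1,2}\cdot h\right).
\]
Let $\cS(\Pi)$ be the space of these functions. They transform under $H(\Q)^+$ by $j(\gamma_1,\tau_1)^lj(\gamma_2,\tau_2)^m$. Let $W_\varphi(h)$ be the coefficient of $\ee(\tau_1+\tau_2)$. It is the restriction to $H(\A_f)$ of a Whittaker function of $\Pi$, multiplied by $|\nu|^{-(l+m)/2}$. The action (H2) maps $\cS(\Pi)$ onto $\cS(\sg\Pi)$, and $W_{\sigma\varphi}$ is given as in (\ref{E:sigmaW}).

For a smooth $V$-valued $(0,q)$-form $\alpha$, define $\cD\alpha$ by applying (\ref{E:D}) to the coefficients and pulling back to $\HH^2$. This operation commutes with $\dbar$, and Lemma \ref{L:equivariance} remains valid for it. For a slowly increasing $G(\Q)^+$-invariant $(0,2)$-form $\alpha$, put
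\[
\cP(\alpha,\varphi)=(2\pi\sqrt{-1})^{-e}\int_{H(\Q)^+\backslash\HH^2\times H(\A_f)}
|\nu(h)|^{-e-1}\,\varphi\cdot\cD\alpha\wedge d\tau\wedge d\zeta\,dh .
\]
The integrand is invariant by Lemma \ref{L:equivariance} and because $\cD$ is homogeneous of order $e$.

\begin{prop}\label{P:period}
The integral $\cP$ induces a pairing $H^2(\cV^{\rm can})\times\cS(\Pi)\to\C$, and
\[
\sigma\,\cP(\alpha,\varphi)=\cP(\sigma\alpha,\sigma\varphi)\qquad(\sigma\in\Aut(\C)).
\]
\end{prop}

\begin{proof}
Choose compatible toroidal compactifications for $H$ and $G$. In the charts at the standard cusps, constant frames trivialize the canonical extensions, and $\partial_{\tau_1},\partial_{\tau_2},\partial_z$ are logarithmic vector fields. So $(2\pi\sqrt{-1})^{-e}\cD$ extends to a differential operator between canonical extensions, which is algebraic by GAGA. Its action on Dolbeault forms is a morphism of the resolutions in (H1), and hence computes the induced map on cohomology.

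On a monomial $\ee({\rm tr}\,TZ)$, the three vector fields divided by $2\pi\sqrt{-1}$ act by the two conjugates of an element of $\K$ and by a rational number. An automorphism $\sigma$ either fixes these two conjugates and $\varepsilon_1,\varepsilon_2$, or interchanges both pairs. Formula (\ref{E:D}) has rational coefficients, and it is symmetric under the simultaneous interchanges $1\leftrightarrow2$ and $l\leftrightarrow m$.

By (H2), the $\sigma$-conjugate of our operator therefore agrees, on the formal charts at the cusps, with the operator for the weight of $\sg\Pi$. Every connected component has a cusp, so the two agree everywhere. Finally, $(2\pi\sqrt{-1})^2d\tau\wedge d\zeta$ is a rational logarithmic $2$-form in these charts. The assertion now follows from (H3) for $H$.
\end{proof}

\section{The zeta integral}\label{S:4}

\subsection{Unfolding}

Let $Z_G$ be the centre of $G$, and $N_H\simeq\K$ the upper unipotent subgroup of $H$. Let $\ff\in\cS_{2+r}(f,\chi)$ and $\varphi\in\cS(\Pi)$ be pure tensors, with $W_\ff=\prod_pW_p$ and $W_\varphi=\prod_pW'_p$. We realize $I_p$ on the functions $W_p$, and we let $\hh_p$ be the factor of $\hh$ at $p$. Put
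\begin{align*}
Z_p(s,W_p,W'_p)&=\int_{Z_G(\Q_p)N_H(\Q_p)\backslash H(\Q_p)}
W_p(\ba(-1)h)\,W'_p(h)\,|\nu(h)|_p^{n+2}\,\hh_p(h)^s\,dh,\\
Z_\infty(s)&=\int_0^\infty\!\!\int_0^\infty\cD\bigl(t^s\,\Psi_0(Y)\bigr)\exp(-4\pi(y_1+y_2))\,dy_1\,dy_2 .
\end{align*}
For $p\nmid2\Delta$, the integral points of $H$, $Z_G$ and $N_H$ have volume $1$.

\begin{prop}\label{P:unfold}
There is a constant $c\in\Q^\times$, depending only on $\K$ and the measures, such that for ${\rm Re}\,s\gg0$,
\[
\cP(\cE(\ff,s),\varphi)=c\,\Delta^{1/2}(2\pi\sqrt{-1})^{-e}\,Z_\infty(s)\prod_pZ_p(s,W_p,W'_p).
\]
\end{prop}

\begin{proof}
The set $P(\Q)^+\backslash G(\Q)^+$ is the set of $\Q$-lines in $\K^2$. If $\K$ is a field, then $H(\Q)^+$ acts transitively on it. If $\K$ is split, there are two further orbits, formed by the lines lying in one of the two factors. The stabilizer of such a line has unipotent radical contained in the corresponding conjugate of $N_P$. These two orbits therefore contribute zero, since $\varphi$ is cuspidal.

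The stabilizer of the base point is
\[
R=H\cap P=Z_G\cdot\ba(\GL_1)\cdot N_H,
\]
and $x\in N_H$ translates $\tau$ by ${\rm tr}\,x$. The form $\omega_\ff$ is the sum of the translates under $\ba(\Q_{>0})$ of its Fourier term
\[
|\nu(g)|^{k+2}\,W_\ff(\ba(-1)g)\,\overline{\ee(\tau)}\,\Psi_0(Y)\,d\bar\tau\wedge d\bar\zeta .
\]
So the integral unfolds to the quotient by $Z_G(\Q)N_H(\Q)$.

The operator $\cD$ commutes with multiplication by the antiholomorphic function $\overline{\ee(\tau)}$. Integration over $N_H(\Q)\backslash N_H(\A)$ then extracts $W_\varphi$. For the measure $dx_1dx_2$ at infinity, this quotient has volume in $\Delta^{1/2}\Q^\times$. It remains to note that $d\bar\tau\wedge d\bar\zeta\wedge d\tau\wedge d\zeta$ restricts to a rational multiple of $dx_1dy_1dx_2dy_2$, and that $k+2-e-1=n+2$.
\end{proof}

\subsection{Local integrals}

\begin{lemma}\label{L:arch}
The integral $Z_\infty(s)$ is holomorphic for ${\rm Re}\,s>-\frac12$. Moreover $(2\pi\sqrt{-1})^{-e}Z_\infty(0)$ lies in $\pi^{1-k}\Q^\times$ and is symmetric in $l$ and $m$.
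\end{lemma}

\begin{proof}
Put $\eta={\rm Im}\,z$ and $y=y_1+y_2$. We have
\[
\Psi_0(Y)[j]=\frac{(y_1+\eta)^j(y_2+\eta)^{d-j}}{(y+2\eta)^{r+1}},\qquad
t=4\Delta\,\frac{y_1y_2-\eta^2}{y+2\eta}.
\]
Apply Cauchy's estimates in the variables $(y_1,y_2,\eta)$, on the polydisc about $(y_1,y_2,0)$ with radii $\frac1{10}(y_1,y_2,\sqrt{y_1y_2})$. On this polydisc $|y_i+\eta|\ll\sqrt{y_iy}$. We obtain, locally uniformly in $s$,
\[
\cD\bigl(t^s\Psi_0(Y)\bigr)\ll
y_1^{(l+r-1)/2}\,y_2^{(m+r-1)/2}\,y^{d/2-r-1}\,(y_1y_2/y)^{{\rm Re}\,s}.
\]
The right side is homogeneous of degree $n-2+{\rm Re}\,s$, and $n\ge1$. This gives convergence and holomorphy.

We may thus put $s=0$ under the integral sign. As $\cD$ has constant coefficients, $\cD(\Psi_0(Y))=(2\sqrt{-1})^{-e}(\cD\Psi_0)(y_1,y_2)$. By Lemma \ref{L:value} and the beta integral,
\[
Z_\infty(0)=(2\sqrt{-1})^{-e}\,C\,\frac{a!\,b!}{(d+1)!}\,\frac{\Gamma(n)}{(4\pi)^n}.
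\]
Since $n+e=k-1$, the lemma follows.
\end{proof}

Call $p$ \emph{good} if $p\nmid2\Delta N$ and $\Pi_p$ is unramified. For good $p$, let $A_f$ be a matrix whose eigenvalues are the roots $\alpha,\beta$ of the Hecke polynomial of $f$. Let $A_\Pi$ be $p^{(l+m-2)/2}$ times the Satake parameter of $\As(\Pi)_p$. It lies in ${\rm GO}_4(\C)$ and has multiplier $\mu_p=p^{l+m-2}\omega_\Pi(p)$. The Euler factor is
\[
L_p(s,f\times\Pi)=\det(1-p^{-s}A_f\otimes A_\Pi)^{-1}.
\]
If $p$ splits in $\K$, then $A_\Pi=A_1\otimes A_2$, where $A_1,A_2$ are the two Satake parameters multiplied by $p^{(l-1)/2}$ and $p^{(m-1)/2}$. Write $t_j(A)={\rm tr}\,\Sym^jA$.

\begin{lemma}\label{L:unram}
If $p$ is good and $W_p,W'_p$ are spherical with value $1$ at the identity, then
\[
Z_p(s,W_p,W'_p)=\frac{L_p(n+s,f\times\Pi)}{L_p(r+1+2s,\Ad f\otimes\chi)}.
\]
\end{lemma}

\begin{proof}
Put $X=p^{-n-s}$. In our normalization, $W_p(\mm(p^i\ba(p^j),1))=(p\det A_f)^i\,t_j(A_f)$.

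Suppose first that $p$ splits. The double cosets that contribute are represented by $h=(p^i\ba(p^j),\ba(p^{j+2i}))$ with $i,j\ge0$, and for $i>0$ also by the element with the two components interchanged. The lower right block of $h$ has determinant $p^i$ and primitive last row. Hence $h\in N_P(\Q_p)\,\mm(p^i\ba(p^j),1)\,G(\Z_p)$. The double coset has volume $p^{2i+2j}$, and we get
\begin{equation}\label{E:sum}
Z_p=\sum_{i,j\ge0}(\det A_f)^i\,t_j(A_f)\,T_{ij}\,X^{j+2i}.
\end{equation}
Here $T_{0j}=t_j(A_1)t_j(A_2)$, and for $i>0$,
\[
T_{ij}=(\det A_1)^i\,t_j(A_1)\,t_{j+2i}(A_2)+(\det A_2)^i\,t_{j+2i}(A_1)\,t_j(A_2).
\]
Thus $T_{ij}$ is the trace of $A_\Pi$ on the representation of ${\rm GO}_4$ attached to the partition $(j+i,i)$.

If $p$ is inert, only the elements $\ba(p^j)$ occur. Then (\ref{E:sum}) still holds with $T_{ij}$ equal to this trace. Indeed, $A_\Pi$ has the form $v\otimes w\mapsto Aw\otimes v$, so the trace is $t_j(A)=W'_p(\ba(p^j))$ for $i=0$, and zero for $i>0$.

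By $(\GL_2,{\rm O}_4)$ duality \cite{How95}, the sum (\ref{E:sum}) is the graded trace of $A_f\otimes A_\Pi$ on the harmonic part of $\Sym(\C^2\otimes\C^4)$. Also by \cite{How95}, the full symmetric algebra is the tensor product of this harmonic part with the polynomial algebra on the three quadratic invariants of ${\rm O}_4$. Therefore
\[
Z_p=\frac{\det(1-\mu_pX^2\,\Sym^2A_f)}{\det(1-X\,A_f\otimes A_\Pi)}.
\]
Finally, $\mu_pX^2\det A_f=\chi(p)p^{-r-1-2s}$.
\end{proof}

For any $p$, let $I_p^c\subset I_p$ consist of the functions supported on the open set $P(\Q_p)H(\Q_p)$ whose restriction to $H(\Q_p)$ is compactly supported modulo $Z_GN_H$. This space is stable under $H(\Q_p)$. We let $\sigma$ act on local functions by the formula (\ref{E:sigmaW}).

\begin{lemma}\label{L:ram}
For $W_p\in I_p^c$, the integral $Z_p(s,W_p,W'_p)$ is entire, and its value at $s=0$ is equivariant. This value is non-zero for some $W_p\in I_p^c$ and some $W'_p$.
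\end{lemma}

\begin{proof}
The integral is a finite sum. Equivariance follows from the substitution $h\mapsto\ba(u_{\sigma,p})h$, which preserves the measure. The sections supported on the open orbit form the representation of $H(\Q_p)$ compactly induced from $R(\Q_p)$. The Kirillov model of $\pi(f)_p$ contains $C_c^\infty(\Q_p^\times)$. Hence every smooth function on $H(\Q_p)$ that transforms correctly under $Z_GN_H$, and is compactly supported modulo that group, is the restriction of an element of $I_p^c$. Any non-zero $W'_p$ pairs non-trivially with such a function.
\end{proof}

The next lemma is needed only to produce admissible data in the exceptional case.

\begin{lemma}\label{L:exc}
In the exceptional case, let $p$ be a good prime that splits in $\K$ and satisfies $\chi(p)=1$. Then $Z_p(0,W_p,W'_p)\ne0$ for some $W_p\in I_p^c\cap I_p^0$ and some $W'_p$.
\end{lemma}

\begin{proof}
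All groups in this proof are taken over $\Q_p$. Let $\Pi'_p$ be the representation of $H$ on the functions $|\nu|_p^{n+2}W'_p$. If the assertion fails, then by Lemma \ref{L:ram} some irreducible constituent $\Sigma$ of $(\Pi'_p)^\vee$ is an $H$-subquotient of $I_p/I_p^0$.

We first identify this quotient. Denote by $(x_1,x_2,x_3)$ the character of the diagonal torus given by
\[
\mm({\rm diag}(\nu/w,w),\lambda)\longmapsto x_1^{{\rm ord}\,\nu}x_2^{{\rm ord}\,w}x_3^{{\rm ord}\,\lambda}.
\]
The square root of the modulus character of the Borel subgroup is $(p^{-3/2},p,p^2)$. The representation $I_p$ is the principal series with normalized character $(p^{3/2}\alpha,\beta/\alpha,p)$, and $I_p/I_p^0$ is its spherical constituent. This character is Weyl conjugate to $(p^{5/2}\alpha,p^{-1},\beta/\alpha)$. So $I_p/I_p^0$ is a subquotient of the unnormalized induction ${\rm Ind}_P^G\vartheta$ of the character $\vartheta=(p\alpha,1,p^2\beta/\alpha)$ of $P$.

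Filter ${\rm Ind}_P^G\vartheta$ by $H$-orbits. On the piece belonging to a closed orbit, one factor $\SL_2$ acts trivially, so $\Sigma$ does not occur there. The open orbit gives the compact induction of $\vartheta$ from $R$ to $H$. This is parabolically induced from a module for the diagonal torus on which $\ba(p)$ acts by $p\alpha$, or by $p^2\alpha$ after normalization.

The normalized inducing character of $(\Pi'_p)^\vee$ and its Weyl conjugates take the values $p^{n+1}/\gamma$ at $\ba(p)$, where $\gamma$ runs over the eigenvalues of $A_\Pi$. Comparison of Jacquet modules gives
\begin{equation}\label{E:coincidence}
\alpha\gamma=p^{n-1}\quad\text{for some eigenvalue $\gamma$ of $A_\Pi$}.
\end{equation}

Now fix a $p$-adic valuation on $\overline\Q$ with ${\rm ord}\,p=1$. Since $p$ splits in the CM field of $f$, we may label the roots so that $\alpha$ is a unit. The numbers $t_j(A_1)t_j(A_2)$ are Fourier coefficients of a newform in $\cS(\Pi)$, so they have bounded denominators. Their generating series is $(1-\mu_pX^2)/\det(1-XA_\Pi)$. It follows that every $\gamma$ is integral.

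As $\mu_p/\gamma$ is also an eigenvalue, we get ${\rm ord}\,\gamma\le l+m-2$. But $r=1$ implies $n-1\ge l+m-1$. This contradicts (\ref{E:coincidence}).
\end{proof}

\section{Proof of main results}\label{S:5}

\subsection{Proof of Theorem \ref{T:main}}

We use the following theorem \cite{Stu}.

\begin{thm}[Sturm]\label{T:Sturm}
Let $0\le r\le k-2$, and let $\eta$ be a Dirichlet character with $\eta(-1)=(-1)^r$. For any finite set $S$ containing the ramified primes, the non-zero number
\[
\frac{L^S(r+1,\Ad f\otimes\eta)}{\pi^{k+2r+1}\,\gs(\eta)^2\,\<f,f\>}
\]
is equivariant.
\end{thm}

In the normalization of $L(s,f\times\Pi)$, the local Weil--Deligne representations are compatible with $\Aut(\C)$ (cf.\ \cite[Lemma 5.2]{Che20}). So the Euler factors at integers are equivariant. They are finite and non-zero at the centre and to its right, because $\pi(f)_p$ is tempered and the exponents of $\Pi_p$ have absolute value less than $\frac14$.

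Suppose first that $2n\ge k+l+m-2$ and that (\ref{E:notselfdual}) holds. Let $S$ consist of the primes that are not good, together with one prime as in Lemma \ref{L:exc} in the exceptional case. Choose local data in $S$ by Lemmas \ref{L:ram} and \ref{L:exc}, and spherical data outside $S$. The resulting $\ff$ is admissible.

As $\varphi$ is rapidly decreasing, the identity of Proposition \ref{P:unfold} continues to $s=0$. By Lemmas \ref{L:arch} and \ref{L:unram}, it reads
\[
\frac{\cP(\cE(\ff),\varphi)}{\<f,f\>}
=c'\cdot\frac{\Delta^{1/2}\,L^S(n,f\times\Pi)}{\pi^{k-1}\,\<f,f\>\,L^S(r+1,\Ad f\otimes\chi)}
\cdot\prod_{p\in S}Z_p(0,W_p,W'_p).
\]
Here $c'\in\Q^\times$ is the same for all conjugates of the data. The left side is equivariant by Propositions \ref{P:rational} and \ref{P:period}. The last product is equivariant and non-zero. Theorem \ref{T:Sturm} now shows that
\[
\frac{L^S(n,f\times\Pi)}{\pi^{2k+2r}\,\Delta^{1/2}\,\gs(\chi)^2\,\<f,f\>^2}
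\]
is equivariant. Since $2k+2r=4n+4-2l-2m$, the theorem holds for $n$.

Next suppose that $r=0$ and $\chi=1$. We apply \cite[Theorem 1.4]{Che20} to the cubic algebra $\Q\times\K$. It states that all conjugate central values vanish if the root number is $-1$. Otherwise $L(n,f\times\Pi)/(\Delta^{1/2}\pi^2\,\Omega\,\Omega^\vee)$ is equivariant, where $\Omega$ and $\Omega^\vee$ are certain coherent cohomological periods. By \cite[Lemma 2.8 and Corollary 2.10]{Che20}, each of these periods is $(2\pi\sqrt{-1})^k\pi^{-1}\<f,f\>$ times a non-zero equivariant number. This is the required statement.

Finally, let $n$ lie to the left of the centre, and put $n'=k+l+m-2-n$. The archimedean factor is
\[
\Gamma_\C(s)\,\Gamma_\C(s-l+1)\,\Gamma_\C(s-m+1)\,\Gamma_\C(s-l-m+2),
\]
and the archimedean root number is $1$. The functional equation therefore gives
\[
L(n,f\times\Pi)=c''\,\pi^{4(n-n')}\prod_p\varepsilon_p(n)\cdot L(n',\bar f\times\Pi^\vee),
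\]
where $c''\in\Q^\times$ depends only on $k$, $n$ and $\{l,m\}$. The determinant of the eight-dimensional parameter is $\chi^4$ times an integral power of the norm. Hence $\prod_p\varepsilon_p(n)/\gs(\chi)^4$ is equivariant by \cite[\S\,5]{Del79}. As $\gs(\chi)\gs(\chi^{-1})$ is equivariant, the theorem for $n$ follows from the theorem for $(\bar f,\Pi^\vee,n')$.\qed

\subsection{Proof of Theorem \ref{T:Artin}}

We first put $\rho$ in Asai form, as in \cite{Ram02}. We have ${\rm PGO}_4={\rm PGL}_2^2\rtimes\Z/2\Z$. Let $\K$ be the \'etale quadratic algebra cut out by the map to $\Z/2\Z$. The projectivization of $\rho$ is induced from a two-dimensional projective representation over $\K$, by which we mean a pair of them if $\K$ is split. By Tate's theorem this lifts to an Artin representation $\rho_0$. Then
\[
\rho\simeq\As(\rho_0)\otimes\eta
\]
for a Dirichlet character $\eta$. Since $\rho$ is irreducible, so is each component of $\rho_0$.

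Let $\chi$ be the multiplier of $\rho$ and $\eta_\K$ the character of $\K$. Then $\det\rho=\chi^2\eta_\K$. The element $\rho(c)$ has eigenvalues $1,1,-1,-1$, so $\eta_\K$ is even and $\K$ is real. Thus $\rho(c)=\pm c_1\otimes c_2$, where $c_1,c_2$ are the images under $\rho_0$ of the two complex conjugations. One of them has determinant $-1$, because the trace is zero. Both do, because $\det c_1\det c_2=\chi(-1)=1$.

So $\rho_0$ is totally odd. By Khare--Wintenberger \cite{KW09} and Pilloni--Stroh \cite{PS16}, it is attached to a cuspidal representation $\Pi$ of weight $(1,1)$. Moreover $\sg\rho_0$ is attached to $\sg\Pi$.

Let $f_E$ be the newform of $E$, and $f$ the newform of $f_E\otimes\eta$. Then $L(s,E,\rho)$ and $L(s,f\times\Pi)$ have the same Euler factors at all good primes. The other factors of both are finite, non-zero and equivariant at $s=1$. By Theorem \ref{T:main}, the number
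\[
\frac{L(1,E,\rho)}{\Delta^{1/2}\,\gs(\chi)^2\,(\pi^2\<f,f\>)^2}
\]
is equivariant.

The ratio $\Delta^{1/2}\gs(\chi)^2/\gs(\det\rho)$ is equivariant. So is $\<f,f\>/\<f_E,f_E\>$, by Theorem \ref{T:Sturm} for the trivial character, since $f$ and $f_E$ have the same adjoint $L$-function. Finally, a modular parametrization of $E$ shows that $\pi^2\<f_E,f_E\>\in\Q^\times\cdot\Omega_+|\Omega_-|$. As $d^+=d^-=2$, the theorem follows.\qed

\subsection{Proof of Corollary \ref{C:BSD}}

Write ${\rm Ind}_F^\Q1=1\oplus\rho$. The Galois group of the closure of $F$ is $A_5$ or $S_5$, so $\rho$ is irreducible and orthogonal. Complex conjugation fixes exactly one embedding of $F$, so ${\rm tr}\,\rho(c)=0$. The abelian field is linearly disjoint from $F$, whence
\[
{\rm Ind}_L^\Q1=\bigoplus_\psi\bigl(\psi\oplus(\rho\otimes\psi)\bigr),
\]
where $\psi$ runs over its characters.

The multiplier $\psi^2$ of $\rho\otimes\psi$ is even. So Conjecture \ref{C:Artin} holds for every summand, and hence for ${\rm Ind}_L^\Q1$. This representation is fixed by $\Aut(\C)$, and it has $d^+=r_1+r_2$ and $d^-=r_2$. The Gauss sum of its determinant is a rational multiple of $(\sqrt{-1})^{r_2}|D_L|^{1/2}$. The corollary follows.\qed

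\end{document}
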